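# Large Hodge loci of hypersurfaces come from small subvarieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth hypersurface of degree $d$ in a smooth projective variety $Y$. We prove that a vanishing cohomology class whose Hodge locus has codimension $c$ is supported, modulo the cohomology of $Y$, on a subvariety imposing $O(c)$ conditions on forms of degree $d$. We deduce the Hodge conjecture for hypersurfaces of $\mathbb P^{2k+1}$ outside codimension $\varepsilon d^{k+3}$. For fourfolds this is a fixed positive fraction of the dimension of the whole parameter space. We also prove two conjectures of Otwinowska. On every smooth threefold we prove the sharp Green–Voisin theorem, and Harris's finiteness conjecture in codimension below $\varepsilon d^3$.

## 1. Introduction

### 1.1. Setting

Let $Y\subset\mathbb P^N$ be a smooth connected complex projective variety of dimension $n\ge3$. Let $d\geq 1$, and let $L$ be a line bundle such that **$L(-d)$ is globally generated**. This covers $\mathcal O_Y(d)$, the $(-d)$-regular bundles of Lopez and Maclean [LM], and $K_Y(d+n+1)\otimes A$ with $A$ nef.

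Let $U\subset H^0(Y,L)$ be the open set of sections $f$ defining a smooth hypersurface $X_f$. Cohomology has complex coefficients unless stated otherwise. For $X=X_f$ there is an orthogonal decomposition of rational Hodge structures
$$H^{n-1}(X)=H^{n-1}(X)_{\rm van}\oplus H^{n-1}(Y)|_X .$$

Let $1\le p\le n-1$ and $\lambda\in F^pH^{n-1}(X)_{\rm van}$. The *Hodge locus* of $\lambda$ is the germ at $f$ of the analytic subset of $U$ on which the flat transport of $\lambda$ stays in $F^p$. Let $c^p(\lambda)$ be its codimension, that is, the least codimension of a component. Thus $c^1(\lambda)\le c^p(\lambda)$.

We say that $\lambda$ is **carried by** a closed algebraic subset $B\subset X$ if $\lambda|_{X\setminus B}$ is the restriction of a class on $Y$.

When $n=3$, the Noether–Lefschetz locus $\mathrm{NL}(L)\subset U$ is the set where $\operatorname{Pic}Y\to\operatorname{Pic}X_f$ is not surjective. Its components are taken with their reduced structure.

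### 1.2. Earlier results

The guiding principle of the subject is that a Hodge locus of small codimension should be explained by a subvariety of low degree.

For surfaces in $\mathbb P^3$, Green and Voisin proved that every component of the Noether–Lefschetz locus has codimension at least $d-3$. For $d\ge5$, equality holds only for surfaces containing a line [G1, G2, V1]. Voisin identified the next component [V2]. There are analogous bounds for some toric threefolds [BG]. For arbitrary threefolds, Lopez and Maclean [LM] proved lower bounds of the form $d-C(Y)$ under auxiliary hypotheses. Their constant is unbounded as $Y$ varies.

The strongest previous result in all dimensions is due to Otwinowska [O1, O2]. Take $L=\mathcal O_Y(d)$, $p\le (n-1)/2$ and $\eta>0$. Suppose that $\lambda\neq0$ and
$$c^p(\lambda)\le b\,d^p/p!,\qquad d\ge C(Y,\eta)\,b^{\alpha},\qquad \alpha=2^{h^0(\mathcal O_Y(1))-1}.$$
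She proves that $n-1=2p$ and that $\lambda$ is carried by a $p$-dimensional subset of degree at most $(1+\eta)b$. In $\mathbb P^{2k+1}$ this gives the Hodge conjecture for loci of codimension up to order $d^{k+1/\alpha}$. She conjectured that a bound linear in $b$ suffices, and that the restriction on $p$ is unnecessary [O2, Introduction].

Harris conjectured that in $\mathbb P^3$ only finitely many components have codimension below the maximal value $\binom{d-1}3$. Ciliberto and Green proposed that such components come from reducible surface sections of degree at most $d-4$. Voisin disproved Harris's conjecture [V3], and the range of codimensions in which finiteness holds remained open; see [Da]. Maclean [M] proved a weak form of the Ciliberto–Green conjecture in codimension up to order $d^3$, for Hodge loci in $\mathbb P^3$ that are *reduced* as schemes. Baldi, Klingler and Ullmo proved that the components of non-maximal codimension are not Zariski dense [BKU].

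### 1.3. New results

Write $h_W$ for the Hilbert function of a reduced closed subset $W\subset\mathbb P^N$, and set
$$\delta=\Big\lfloor\frac{d-1}2\Big\rfloor,\qquad \varepsilon=\frac1{2^{3n+1}\,n!}.$$

**Theorem 1 (support theorem).** *Let $d>2n$ and $\lambda\in F^1H^{n-1}(X)_{\rm van}$. There is a closed algebraic subset $W\subset Y$ such that $\lambda$ is carried by $W\cap X$ and*
$$h_W(\delta)\le 2^N c^1(\lambda).$$
*Conversely, suppose that $L=\mathcal O_Y(d)$ and that forms of degree $d$ span $H^0(L)$. If $\lambda\in F^p$ is carried by $W\cap X$, then $c^p(\lambda)\le h_W(d)\le3^Nh_W(\delta)$.*

Under the last hypothesis, the smallest support of a class therefore determines the codimension of its Hodge locus up to a bounded factor. The class need not be rational, its Hodge locus need not be reduced, and $X$ need not be general in that locus.

**Theorem 2.** *Let $d>2n$, let $\lambda\in F^1H^{n-1}(X)_{\rm van}$, and put $c=c^1(\lambda)$.*

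*(a) Suppose $0\le r\le n-1$ and $c<\varepsilon d^{r+1}$. Then $\lambda$ is carried by $W\cap X$, where $\dim W\le r$ and the $r$-dimensional part of $W$ has degree at most $c/(2\varepsilon d^r)$. If $r=n-1$, or if $L=\mathcal O_Y(d)$ and $2r\ge n$, then $\dim(W\cap X)\le r-1$.*

*(b) If $c<\varepsilon d^n$, then $\lambda$ is carried by a proper hypersurface section of $X$ of degree at most $\frac12(c/\varepsilon)^{1/n}<d/2$.*

**Theorem 3 (Hodge conjecture).** *Let $d>2n$.*

*(a) Let $n=2k+1$ with $k\ge2$. If $k\ge3$, assume $L=\mathcal O_Y(d)$. Every rational Hodge class $\lambda\in H^{2k}(X)_{\rm van}$ with*
$$c^k(\lambda)<\varepsilon\, d^{\,k+3}$$
*is the sum of an algebraic class and the restriction of a Hodge class of $Y$.*

*(b) Let $Y=\mathbb P^n$, $L=\mathcal O(d)$ and $1\le p\le(n-1)/2$. Every primitive class $\lambda\in F^p$ with $c^p(\lambda)<\varepsilon d^{\,n-p+1}$ vanishes outside an algebraic subset of codimension $p$ in $X$.*

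Part (b) gives the generalized Hodge conjecture in this range. In $\mathbb P^5$ the proof gives more precise constants (Remark 5.1). The smooth fourfolds of degree $d$ violating the Hodge conjecture, if there are any, lie in a countable union of subvarieties of codimension at least
$$\Big(\frac1{243}-o(1)\Big)\dim U .$$
This has order $d^5$, whereas Otwinowska's theorem gives order $d^{2+1/32}$. The exponent $k+3$ cannot be increased, for any $k\geq 2$, without proving the Hodge conjecture for *all* smooth fourfold hypersurfaces of large degree (§7).

The next theorem proves both of Otwinowska's conjectures, with a constant independent of $Y$.

**Theorem 4.** *For every $\eta>0$ there is $C=C(n,\eta)$ with the following property. Let $L=\mathcal O_Y(d)$, $b\ge1$, $d\ge Cb$ and $1\le p\le n-1$. If $0\ne\lambda\in F^pH^{n-1}(X)_{\rm van}$ and $c^p(\lambda)\le b\,d^p/p!$, then $n-1=2p$, and $\lambda$ is carried by a subset of pure dimension $p$ and degree less than $(1+\eta)b$.*

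Finally, we solve the problem of Lopez and Maclean in sharp form.

**Theorem 5 (threefolds).** *Let $n=3$. Put $a=4$ if $(Y,\mathcal O_Y(1))=(\mathbb P^3,\mathcal O(1))$, put $a=3$ if it is a quadric or a linear $\mathbb P^2$-bundle over a curve, and put $a=2$ otherwise.*

*(a) Every component of $\mathrm{NL}(L)$ has codimension at least $d+1-a$. If $d\ge5$, a component attaining this bound consists of surfaces containing a line. For each value of $a$ the bound is attained.*

*(b) If $d\ge7$, only finitely many components have codimension less than $\varepsilon d^3$.*

The exponent in (b) is optimal, since in $\mathbb P^3$ infinitely many components have codimension $\binom{d-1}3$ [CHM]. We do not claim that $\varepsilon$ is optimal.

### 1.4. Method

The use of the Macaulay–Gotzmann theorems in this subject is due to Green. Differentiating products in a moving ideal goes back to Voisin [V2] and Otwinowska. Expanding a period along a linear family and then applying monodromy is Otwinowska's idea [O2].

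Those works study an ideal attached to the class. We instead attach a system $J$ of forms of degree $\delta$ to the tangent space of the *reduced* Hodge locus. Macaulay's inequality for a dual module shows that $J$ is large (§2). A short induction shows that a period vanishes to all orders in the directions of $J^2$ (§4). A monodromy lemma then places the class on the base locus of $J$ (§3). No regularity bound for that base locus is needed.

## 2. Lemmas on polynomials

Let $S=\mathbb C[x_0,\dots,x_N]$ and $s_m=\dim S_m=\binom{m+N}N$. A product of subspaces of $S$ means the span of the products. We write $\operatorname{Bs}J\subset\mathbb P^N$ for the common zero set of $J$.

**Lemma 2.1** (a weak form of Macaulay's bound). *If a graded $S$-module $M$ is generated by a finite-dimensional $M_0$, then $\dim M_m/s_m$ is non-increasing for $m\ge0$.*

*Proof.* Filtering $M$ by adding one generator at a time reduces us to $M=S/I$. Passing to an initial ideal, we may assume $I$ is monomial.

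For each monomial $v\notin I$ of degree $m$ and each $i$, give the pair $(v,i)$ weight $1+\deg_{x_i}v$. The total weight is $(m+N+1)\dim M_m$. For a monomial $u\notin I$ of degree $m+1$, the pairs with $x_iv=u$ have total weight $m+1$. Hence
$$(m+1)\dim M_{m+1}\le(m+N+1)\dim M_m .$$
Since $s_{m+1}/s_m=(m+N+1)/(m+1)$, the lemma follows. ∎

Fix an integer $e\ge0$. For a subspace $T\subset S_d$, define
$$J(T)=\{P\in S_\delta:\ P\,S_{d+e-\delta}\subset T\,S_e\}.\tag{1}$$

**Lemma 2.2.** $\displaystyle\operatorname{codim}J(T)\le\frac{s_{d+e-\delta}}{s_e}\operatorname{codim}T.$

*Proof.* Let $S$ act on $\bigoplus_j S_j^*$ by $(P\varphi)(Q)=\varphi(PQ)$. Put
$$M_0=(TS_e)^\perp\subset S_{d+e}^*,\qquad M_j=S_jM_0\subset S^*_{d+e-j}.$$
Every element of $M_e$ kills $T$, so $\dim M_e\le\operatorname{codim}T$. The annihilator of $M_{d+e-\delta}$ in $S_\delta$ is $J(T)$. Apply Lemma 2.1 to $\bigoplus_j M_j$. ∎

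For Theorem 5(a) we need a sharper estimate in very small codimension.

**Lemma 2.3.** *Let $c=\operatorname{codim}T\le d$. Assume that $c\le e$, or that $c=e+1$ and $e,\delta\ge1$. Then either $\operatorname{codim}J(T)\le c$, or $\operatorname{Bs}J(T)$ lies in a line.*

*Proof.* For $m\ge d$, let $h(m)$ be the codimension of $TS_{m-d}$ in $S_m$. We use two standard facts, valid when $h(m)\le m$. Macaulay's theorem gives $h(m+1)\le h(m)$. Gotzmann's persistence theorem [Go] says that if equality holds, then $h$ is constant from $m$ on.

If $h(d+e)=0$, then $J(T)=S_\delta$. So assume $h(d+e)\ge1$.

Suppose $h(m+1)=h(m)$ for some $d\le m<d+e$. Then $T$ defines a finite scheme $\Gamma$ of length $h(d+e)\le c$. It imposes independent conditions in degree $d+e$, so $TS_e=I_\Gamma(d+e)$. Thus $J(T)$ contains $I_\Gamma(\delta)$ and has codimension at most $c$.

Otherwise $h$ decreases strictly on $[d,d+e]$. This forces $c=e+1$, $h(d+e)=1$ and $h(d+e-1)=2$. Write $TS_e=\ker\varphi$. The pairing $(x,Q)\mapsto\varphi(xQ)$ on $S_1\times S_{d+e-1}$ kills $TS_{e-1}$, so it has rank at most $2$. Its kernel $K\subset S_1$ has codimension at most $2$, and $KS_{\delta-1}\subset J(T)$. ∎

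**Lemma 2.4.** *If $W$ contains a reduced subset of pure dimension $r$ and degree $b\geq 1$, then*
$$h_W(m)\ \ge\sum_{j=0}^{\min(b-1,m)}\binom{m-j+r}r\ \ge\ \min(b,m+1)\,\frac{(m+1)^r}{(r+1)!}.$$

*Proof.* The first inequality is clear if $r=N$. Otherwise, a general linear projection maps the subset birationally onto a hypersurface of degree $b$ in $\mathbb P^{r+1}$, and the sum is the Hilbert function of that hypersurface. For the second inequality, the terms with $0\le j\le m$ are non-increasing, and their total is $\binom{m+r+1}{r+1}\ge(m+1)^{r+1}/(r+1)!$. ∎

## 3. Supports and monodromy

We use three results of Deligne.

* **(D1)** If $A$ is a smooth variety, the lowest weight part $W_jH^j(A)$ is the image of the cohomology of any smooth compactification [D1, 3.2.17].
* **(D2)** In a smooth projective family over a smooth connected algebraic base, every monodromy-invariant class on a fibre extends to any smooth compactification of the total space [D1, 4.1.1].
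* **(D3)** For a closed algebraic subset $B\subset X$, the space $H_B=\ker\big(H^{n-1}(X)\to H^{n-1}(X\setminus B)\big)$ is the sum of the Gysin images of the cohomology of resolutions of the components of $B$ [D2, 8.2.8].

A class is carried by $B$ exactly when it lies in $H_B+H^{n-1}(Y)|_X$. The space $H_B$ is Poincaré dual to the image of $H_{n-1}(B)$.

By (D3), $H_{B\cup B'}=H_B+H_{B'}$, and the Hodge types $(p,q)$ occurring in $H_B$ satisfy $p,q\le\dim B$. Projection onto vanishing cohomology preserves Hodge types. So if a nonzero vanishing class in $F^p$ is carried by $B$, then
$$\dim B\ge p\qquad\text{and}\qquad2\dim B\ge n-1.\tag{2}$$

**Lemma 3.1 (limits).** *Let $f_i\to f$ in $U$, and let $\lambda$ be a flat section of vanishing cohomology near $f$. Suppose $\lambda_{f_i}$ is carried by $B_i$. Let $B\subset X_f$ be a closed algebraic subset containing every accumulation point of every sequence $y_i\in B_i$. Then $\lambda_f$ is carried by $B$.*

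*Proof.* A local trivialization of the family gives diffeomorphisms $\psi_i:X_f\to X_{f_i}$ with $\psi_i^*\lambda_{f_i}=\lambda_f$. As maps to $Y$, they are homotopic to the inclusion and converge uniformly to it.

Choose a neighbourhood $\Omega$ of $B$ in $X_f$ that deformation retracts onto $B$. By compactness, $\psi_i^{-1}(B_i)\subset\Omega$ for large $i$. Modulo $H^{n-1}(Y)$, the class $\lambda_f$ is therefore dual to a class from $H_{n-1}(\Omega)=H_{n-1}(B)$. ∎

The next lemma shows that the vanishing of a single period along an affine family is enough to locate a class.

**Lemma 3.2 (one period suffices).** *Let $f\in U$ and $\lambda\in H^{n-1}(X_f)_{\rm van}$. Let $B\subsetneq Y$ be a closed algebraic subset, and let $V\subset H^0(L)$ be a subspace. Assume that:*

1. *$V$ generates $1$-jets and separates points on $Y^\circ=Y\setminus B$;*
2. *no hypersurface $f+g=0$ with $g\in V$ is singular at a point of $B$;*
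3. *for some nonzero $\theta\in H^0(K_Y\otimes L)$ and all sufficiently small $g\in V$,*
$$\Big\langle\lambda_{f+g},\operatorname{Res}\frac\theta{f+g}\Big\rangle=0.$$

*Then $\lambda$ is carried by $B\cap X_f$.*

*Proof.* Let $\Delta=\{g\in V:f+g\notin U\}$.

*Step 1: $\lambda$ is invariant under $\pi_1(V\setminus\Delta,0)$.* Let $I\subset Y^\circ\times V$ consist of the pairs $(y,g)$ such that $f+g$ has zero $1$-jet at $y$. By assumption 1, $I$ is an affine-space bundle over $Y^\circ$, of dimension $\dim V-1$. By assumption 2, its image in $V$ is $\Delta$. So $\Delta$ is irreducible. If $\Delta$ has codimension at least two, then $V\setminus\Delta$ is simply connected and Step 1 is done.

Otherwise $I\to\Delta$ is generically finite. Let $g_0\in\Delta$ be general and let $(y,g_0)\in I$. Then $\theta(y)\ne0$, and the differential of $I\to V$ at $(y,g_0)$ is injective. The kernel of this differential is the kernel of the Hessian of $f+g_0$ at $y$, so $y$ is a node. Its image $T_{g_0}\Delta$ is the hyperplane $\{g:g(y)=0\}$. Since $V$ separates points, $y$ is the only singular point.

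Choose $g_1\in V$ with $g_1(y)\neq0$, and consider the disc $f_t=f+g_0-tg_1$, which is transverse to $\Delta$. Let $\nu_t$ be its vanishing cycle. In Morse coordinates at $y$ we have
$$(f+g_0)/g_1=\sum z_i^2,\qquad\theta/g_1=u(z)\,dz_1\wedge\dots\wedge dz_n,\qquad u(0)\ne0.$$
For $t>0$, the cycle $\nu_t$ is the real sphere of radius $\sqrt t$. Rescaling gives
$$\int_{\nu_t}\operatorname{Res}\frac\theta{f_t}=\big(\kappa\,u(0)+o(1)\big)\,t^{(n-2)/2},\qquad\kappa\ne0.\tag{3}$$

Let $\lambda'$ be the transport of $\lambda$ to $X_{f_t}$ along any path in $V\setminus\Delta$. By the Picard–Lefschetz formula, a loop around $t=0$ sends $\lambda'$ to $\lambda'\pm\langle\lambda',\nu_t\rangle\nu_t$. By assumption 3 and analytic continuation, both classes pair to zero with $\operatorname{Res}(\theta/f_t)$. Then (3) gives $\langle\lambda',\nu_t\rangle=0$. The conjugates of this loop generate $\pi_1(V\setminus\Delta)$, so $\lambda$ is invariant.

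*Step 2: an invariant class is carried by $B\cap X_f$.* Let
$$\mathcal X=\{(y,g)\in Y\times V:(f+g)(y)=0\}.$$
It is smooth by assumptions 1 and 2. It is connected because it is proper over $V$ with nonempty connected fibres. By (D2) and (D1), $\lambda$ is the restriction of a class $\Lambda\in W_{n-1}H^{n-1}(\mathcal X)$.

The open subset $\mathcal X^\circ$ lying over $Y^\circ$ is an affine-space bundle over $Y^\circ$. Hence $H^{n-1}(Y^\circ)\to H^{n-1}(\mathcal X^\circ)$ is an isomorphism of mixed Hodge structures. By (D1), $\Lambda|_{\mathcal X^\circ}$ comes from $H^{n-1}(Y)$. Restricting to the fibre $g=0$ shows that $\lambda|_{X_f\setminus B}$ comes from $H^{n-1}(Y)$. ∎

## 4. The support theorem

**Proposition 4.1.** *Let $e\ge0$ satisfy $H^0(K_Y\otimes L(-e))\ne0$. Let $Z\subset U$ be a locally closed complex submanifold of codimension $c$. Let $\lambda$ be a flat section of vanishing cohomology over $Z$ with values in $F^1$. For $f$ in a dense subset of $Z$, there is a subspace $T\subset S_d$ of codimension at most $c$ such that $\lambda_f$ is carried by $X_f\cap\operatorname{Bs}J(T)$.*

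*Proof.* It suffices to find one such $f$, since the argument applies to every nonempty open subset of $Z$. We may therefore shrink $Z$ freely.

*Step 1: choices.* Fix $0\ne\omega\in H^0(K_Y\otimes L(-e))$. By Bertini, after shrinking $Z$, there is $\sigma\in H^0(L(-d))$ whose divisor $D$ is smooth, possibly empty, and transverse to $X_f$ for all $f\in Z$. Put
$$T_f=\{P\in S_d:\sigma P\text{ is tangent to }Z\text{ at }f\},\qquad J_f=J(T_f).$$
Then $\operatorname{codim}T_f\le c$. The spaces $T_f$, $T_fS_e$ and $J_f$ are obtained successively as kernels and images of holomorphic maps of vector bundles. On a nonempty open subset of $Z$ these maps have constant rank. So we may assume that the $J_f$ form a holomorphic subbundle of $Z\times S_\delta$.

Take the tube over a cycle dual to $\lambda$ at one point of $Z$. This is a compact $n$-cycle $\tau$ in $Y$, with complex coefficients. For all $f\in U$ near that point, $\tau$ avoids $X_f$ and represents the tube over the dual of $\lambda_f$. Thus
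$$\int_\tau\frac\theta f=2\pi i\,\Big\langle\lambda_f,\operatorname{Res}\frac\theta f\Big\rangle\qquad\text{for }\theta\in H^0(K_Y\otimes L).$$
Shrink $Z$ into this neighbourhood. For $m\ge0$, define linear forms
$$\varphi_{m,f}:S_{e+md}\to\mathbb C,\qquad\varphi_{m,f}(Q)=\int_\tau\frac{\omega\,\sigma^m\,Q}{f^{m+1}} .$$
We omit the subscript $f$ from now on. For fixed $Q$, differentiation in the direction $\sigma P$ gives
$$\partial_{\sigma P}\,\varphi_m(Q)=-(m+1)\,\varphi_{m+1}(PQ).\tag{4}$$
On $Z$ we have $\varphi_0=0$, because $F^1$ is orthogonal to $H^{n-1,0}$.

*Step 2: vanishing to all orders.* Let $\rho=d-2\delta\ge1$. We prove the following statements at every point of $Z$:
$$(A_m)\quad\varphi_m\big(J^{2m-1}S_{e+m\rho+\delta}\big)=0\qquad(m\ge1),$$
$$(B_m)\quad\varphi_{m+1}\big(T\,J^{2m}S_{e+m\rho}\big)=0\qquad(m\ge0).$$
Statement $(B_0)$ follows by differentiating $\varphi_0=0$ along $Z$ and using (4).

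Statement $(B_m)$ implies $(A_{m+1})$, since (1) gives
$$J^{2m+1}S_{e+(m+1)\rho+\delta}=J^{2m}S_{m\rho}\cdot JS_{d+e-\delta}\subset J^{2m}S_{m\rho}\cdot TS_e .$$

To see that $(A_m)$ implies $(B_m)$, take $R\in S_{e+m\rho}$ and local holomorphic sections $P_1,\dots,P_{2m}$ of $J$. Put $Q=P_1\cdots P_{2m}R$. By the Leibniz rule, $Q$ and all its first derivatives along $Z$ lie in $J^{2m-1}S_{e+m\rho+\delta}$. So $\varphi_m$ kills all of them. For $P\in T$, differentiating the identity $\varphi_m(Q)=0$ gives
$$0=\varphi_m(\partial_{\sigma P}Q)-(m+1)\varphi_{m+1}(PQ)=-(m+1)\varphi_{m+1}(PQ).$$
This proves $(B_m)$ and completes the induction.

Now fix $f\in Z$, and fix $R\in S_e$ not vanishing identically on $Y$. For small $G\in J^2S_\rho$, expansion in a geometric series on $\tau$ gives
$$\int_\tau\frac{\omega R}{f+\sigma G}=\sum_{m\ge0}(-1)^m\varphi_m(RG^m)=0,\tag{5}$$
by $\varphi_0=0$ and the statements $(A_m)$.

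*Step 3: the support.* Put $W=Y\cap\operatorname{Bs}J$. If $W=Y$ there is nothing to prove. Otherwise we apply Lemma 3.2 with
$$B=W\cup D,\qquad V=\sigma J^2S_\rho,\qquad\theta=\omega R.$$

Given two points outside $B$, some $P\in J$ vanishes at neither. Since $V\supset\sigma P^2S_\rho$ and $\rho\ge1$, assumption 1 holds.

Every element of $V$ vanishes on $B$, so $f+\sigma G$ can vanish on $B$ only at points of $X_f$. At a point of $W\cap X_f$ its differential is $df\ne0$, since $G$ vanishes there to order at least two. At a point of $D\cap X_f$ its differential is $df+G\,d\sigma$, which is nonzero by transversality. So assumption 2 holds.

Assumption 3 is (5). We conclude that
$$\lambda_f\in H_{W\cap X_f}+H_{D\cap X_f}+H^{n-1}(Y)|_{X_f}.$$
The middle term is the Gysin image of $H^{n-3}(D\cap X_f)$. By the Lefschetz hyperplane theorem on $D$, this group is the restriction of $H^{n-3}(D)$. By transversality, its Gysin image lies in $H^{n-1}(Y)|_{X_f}$. So $\lambda_f$ is carried by $W\cap X_f$. ∎

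**Proof of Theorem 1.** By Kodaira vanishing, $K_Y(n+1)$ is $0$-regular, hence globally generated. So Proposition 4.1 applies with $e=d-n-1$.

Let $X=X_f$ and $c=c^1(\lambda)$. Apply the proposition to the smooth part of a component of codimension $c$ of the Hodge locus. Together with Lemma 2.2, it gives points $f_i\to f$ and subspaces $J_i\subset S_\delta$ of codimension at most $c\,s_{d+e-\delta}/s_e$, such that $\lambda_{f_i}$ is carried by $X_{f_i}\cap\operatorname{Bs}J_i$.

Pass to a subsequence for which $J_i$ converges to some $J$ in a Grassmannian, and put $W=Y\cap\operatorname{Bs}J$. By Lemma 3.1, $\lambda$ is carried by $W\cap X$. Moreover,
$$h_W(\delta)\le\operatorname{codim}J\le c\,\frac{s_{d+e-\delta}}{s_e}.\tag{6}$$
Since $d>2n$, we have $\delta\ge n$, so $d+e-\delta\le2e+1$. The ratio in (6) is therefore at most $\prod_{i=1}^N\frac{2e+1+i}{e+i}\le2^N$.

For the converse, put $B=W\cap X$. By (D3) and strictness, $\lambda$ is the vanishing part of a sum of Gysin images of classes on resolutions of the components of $B$. These classes can be chosen in the steps of the Hodge filtrations that map to $F^p$. The same classes define a flat section, with values in $F^p$, over all nearby hypersurfaces containing $B$. Hence $c^p(\lambda)\le h_W(d)$. Finally, Lemma 2.1 and $d\le2\delta+2$ give
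$$h_W(d)\le(s_d/s_\delta)\,h_W(\delta)\le3^Nh_W(\delta).\qquad∎$$

## 5. Proofs of Theorems 2, 3 and 4

A general linear projection embeds $Y$ in a projective space of dimension at most $2n+1$, without changing $\mathcal O_Y(1)$. In this section we therefore assume $N\le2n+1$. Then $2^N\varepsilon\le1/(2^nn!)$. Note also that $\delta+1\ge d/2$.

**Proof of Theorem 2.** Take $W$ from Theorem 1.

(a) Suppose $W$ contains a subset of pure dimension $r$ and degree $b$. Lemma 2.4 gives
$$\min(b,\delta+1)\le\frac{2^N(r+1)!\,c}{(d/2)^r}\le\frac c{2\varepsilon d^r}<\frac d2\le\delta+1 .$$
Hence $b\le c/(2\varepsilon d^r)<d/2$. A variety of dimension greater than $r$ contains $r$-dimensional subsets of arbitrarily large degree, so $\dim W\le r$.

It remains to show that, in the two stated cases, $X$ contains no $r$-dimensional subvariety of degree less than $d$. If $r=n-1$, this holds because $X$ is irreducible and $\deg X\ge d\deg Y$. Suppose instead that $L=\mathcal O_Y(d)$ and $2r\ge n$. The class of an $r$-dimensional subvariety of $X$ has cohomological degree $2(n-1-r)\le n-2$. By the integral Lefschetz theorem it is the restriction of an integral class $\beta$ on $Y$. The subvariety then has degree $d\int_Y\beta\cdot c_1(\mathcal O(1))^{r+1}$, a positive multiple of $d$.

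(b) Put $t=\lfloor\frac12(c/\varepsilon)^{1/n}\rfloor$, so that $t\le\delta$. The Hilbert function of a reduced set is non-decreasing, and therefore
$$h_W(t)\le2^Nc<\frac{(t+1)^n}{n!}\le\binom{t+n}n\le h_Y(t).$$
Some form of degree $t$ thus vanishes on $W$ but not on $Y$. It does not vanish on $X$, since $t\deg Y<\deg X$. ∎

**Proof of Theorem 3.** (a) Apply Theorem 2(a) with $r=k+2$. We have $r\le n-1$ and $2r\ge n$, and $r=n-1$ when $k=2$. So $\lambda$ is carried by a set $B$ of dimension at most $k+1$.

Let $\widetilde B_i$ be resolutions of the components of $B$ of dimension $k$ or $k+1$. By (D3), the rational class $\lambda$ lies in the image of
$$H^{2k}(Y,\mathbb Q)\oplus\bigoplus_iH^{2(\dim\widetilde B_i-k)}(\widetilde B_i,\mathbb Q)\longrightarrow H^{2k}(X,\mathbb Q).$$
After Tate twists, this is a morphism of polarizable Hodge structures. By semisimplicity, $\lambda$ is the image of a Hodge class. Its components on the $\widetilde B_i$ have degree $0$ or $2$, so they are algebraic by the Lefschetz $(1,1)$ theorem.

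(b) Theorem 2(a) with $r=n-p$ shows that $\lambda$ is carried by a subset of codimension at least $p$ in $X$. Any class restricted from $H^{n-1}(\mathbb P^n)$ is zero, or is supported on a linear section of codimension $(n-1)/2\ge p$. ∎

**Remark 5.1.** Let $Y=\mathbb P^n$, $N=n$ and $L=\mathcal O(d)$. As $d\to\infty$, the ratio in (6) tends to $(3/2)^n$, and $s_\delta/s_d$ tends to $2^{-n}$. Fix $\mu<3^{-n}$. For large $d$, the inequality $c^1(\lambda)\le\mu\dim U$ then gives $h_W(\delta)<s_\delta$. So $\lambda$ is carried by a proper hypersurface section of degree $\delta$.

For $n=5$, the proof above shows that such a Hodge class is algebraic. Since loci of Hodge classes are algebraic [CDK], this gives the constant $1/243$ stated in the introduction.

**Proof of Theorem 4.** Take $C>\max(2n,1/\varepsilon)$. Then $c^1(\lambda)<\varepsilon d^{p+1}$, and Theorem 2(a) applies with $r=p$. So $\lambda$ is carried by a set of dimension at most $p$, and of dimension at most $p-1$ if $2p\ge n$. By (2), this forces $2p=n-1$.

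Let $Z$ be a component of the Hodge locus of codimension $c^p(\lambda)$. Theorem 2(a) applies at every $f'\in Z$. It shows that $\lambda_{f'}$ is carried by a set $B_{f'}$ of pure dimension $p$ and degree at most $b/\varepsilon$. Components of smaller dimension contribute nothing and have been discarded. We now improve the degree bound by counting parameters.

Reduced subsets $B\subset\mathbb P^N$ of pure dimension $p$ and degree $j$ depend on at most
$$N\binom{j+p+1}{p+1}\le N(p+2)j^{p+1}$$
parameters. To see this, choose coordinates in which $B$ misses $x_0=\dots=x_p=0$. For each $i>p$, projection gives an equation $q_i(x_0,\dots,x_p,x_i)$ of degree $j$, monic in $x_i$, vanishing on $B$. These equations cut out a $p$-dimensional set, and $B$ is a union of its components.

By Lemma 2.4, when $j\le d$ each such $B$ imposes at least $j(d-j)^p/p!$ conditions on $H^0(L)$. Let $E_j\subset U$ be the constructible set of hypersurfaces containing some such $B$. Then
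$$\operatorname{codim}E_j\ge\frac{j\,d^p}{p!}\Big((1-j/d)^p-N(p+2)\,p!\,(j/d)^p\Big).$$
For $(1+\eta)b\le j\le b/\varepsilon$ we have $j/d\le1/(\varepsilon C)$. If $C$ is large in terms of $n$ and $\eta$, the bracket exceeds $1/(1+\eta)$. Then $\operatorname{codim}E_j>b\,d^p/p!\ge\operatorname{codim}Z$.

Hence $\deg B_{f'}<(1+\eta)b$ for $f'$ in a dense subset of $Z$. Choose such points converging to $f$. By compactness of the Chow varieties, a subsequence of the corresponding cycles converges. By Lemma 3.1, the support of the limit carries $\lambda$. ∎

## 6. Threefolds: proof of Theorem 5

By the Lefschetz theorems, $f\in\mathrm{NL}(L)$ exactly when $X_f$ has a nonzero rational vanishing class of type $(1,1)$. Let $\Sigma$ be a component of $\mathrm{NL}(L)$, of codimension $c$. There are only countably many rational classes. By Baire's theorem, some nonempty analytic open subset $Z$ of the smooth locus of $\Sigma$ has a nonzero flat rational vanishing section $\lambda$ of type $(1,1)$.

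**Proof of (a).** By the theorem of Sommese and Van de Ven [SV], $K_Y(2)$ is globally generated unless $Y$ is one of the exceptions listed in the statement. For the exceptions, $K_Y(a)$ is globally generated; see also [LM, §4].

We may assume $d\ge a$. Put $e=d-a$, so that $H^0(K_Y\otimes L(-e))\ne0$. Suppose that $c\le e$, or that $c=e+1$ and $d\ge5$. We will show that $\Sigma$ consists of surfaces containing a line and that $c\ge e+1$. This proves both assertions.

By Proposition 4.1 and Lemma 2.3, for $f$ in a dense subset of $Z$ the class $\lambda_f$ is carried by $W\cap X_f$. Here either $W$ lies in a line, or
$$h_W(\delta)\le c\le d-1\le2\delta+1 .$$
By (2), $W\cap X_f$ contains a curve.

By Lemma 2.4, a curve of degree at least $2$ has $h(\delta)\ge2\delta+1$. So $X_f$ contains a line unless $c=d-1=2\delta+1$. That case requires $a=2$ and $d\ge5$, hence $\delta\ge2$. A curve of degree at least $3$ then has $h(\delta)\ge3\delta>2\delta+1$. So in that case $X_f$ contains a line or a smooth conic.

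Consider an irreducible family of lines or smooth conics in $Y$.

* If it covers $Y$, its general member $\Gamma$ is free. The family then has dimension at most $h^0(N_{\Gamma/Y})=-K_Y\cdot\Gamma\le a\deg\Gamma$.
* Otherwise its members lie in a surface. A finite linear projection of that surface to $\mathbb P^2$ maps only finitely many members to a given plane curve. The family then has dimension at most $2$ for lines, and at most $5$ for conics.

A line imposes at least $d+1$ conditions on $H^0(L)$, and a conic at least $2d+1$. This follows by multiplying $S_d$ by a section of $L(-d)$ that is nonzero on the curve.

The closed locus of surfaces containing a line therefore has codimension at least $d+1-a$. When $a=2$ and $d\ge5$, the locus of surfaces containing a smooth conic has codimension at least $2d-4>d-1$, so its closure cannot contain $\Sigma$. Hence $\Sigma$ lies in the locus of surfaces containing a line, and $c\ge d+1-a$.

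For sharpness, take $L=\mathcal O_Y(d)$ with $d\ge5$, and suppose $Y$ contains an $a$-dimensional family of lines. This holds for $\mathbb P^3$, for quadrics, for linear $\mathbb P^2$-bundles, and, with $a=2$, for cubic threefolds. Each line imposes exactly $d+1$ conditions, and the general surface containing it is smooth. That surface has $p_g>0$, so it contains only finitely many lines. The class of the line does not come from $\operatorname{Pic}Y$, since classes from $Y$ have degree divisible by $d$. These surfaces therefore give a component of codimension exactly $d+1-a$. ∎

**Proof of (b).** Let $E\subset U$ be the set of $f$ such that $X_f$ contains an effective curve of degree at most $d\deg X_f$ whose class has nonzero vanishing part. The last condition is locally constant in families of cycles. So $E$ is the image of a union of connected components of a relative Chow variety that is projective over $U$. Thus $E$ is a closed algebraic subset of $U$, contained in $\mathrm{NL}(L)$.

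If $c<\varepsilon d^3$, Theorem 2(b) gives $Z\subset E$, and hence $\Sigma\subset E$. By maximality, $\Sigma$ is one of the finitely many irreducible components of $E$. ∎

For $\mathbb P^3$, Remark 5.1 gives finiteness up to codimension $\big(\frac1{27}-o(1)\big)\binom{d-1}3$.

## 7. The exponent $k+3$

For $k=2$, the exponent in Theorem 3(a) is already that of $\dim U$. The following proposition shows what it would take to increase it for larger $k$.

**Proposition 7.1.** *Fix $k\ge3$ and $d\ge3$. Suppose that, on smooth hypersurfaces of degree $d$ in $\mathbb P^{2k+1}$, every primitive Hodge class with $c^k(\lambda)\le\binom{d+k+3}{k+3}$ is algebraic. Then the Hodge conjecture holds for every smooth hypersurface of degree $d$ in $\mathbb P^5$.*

*Proof.* Let $M=\{q(x_0,\dots,x_5)=0\}$ be such a fourfold. The hypersurface
$$X=\Big\{q(x)+\sum_{i=1}^{k-2}(y_i^d-z_i^d)=0\Big\}\subset\mathbb P^{2k+1}$$
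is smooth. Its section by $W=\{y=z\}\cong\mathbb P^{k+3}$ is a cone over $M$. Taking cones defines an algebraic correspondence $\Phi:H^4(M)\to H^{2k}(X)$.

Write $h$ for the hyperplane class. We have $\Phi(h^2)=h^k$ and ${}^t\Phi(h^k)=h^2$, so both maps preserve primitive classes. As $q$ varies, ${}^t\Phi\circ\Phi$ commutes with monodromy. The monodromy representation on $H^4(M,\mathbb C)_{\rm prim}$ is irreducible, so ${}^t\Phi\circ\Phi$ acts there as a rational scalar independent of $q$.

This scalar is nonzero. Indeed, choose $M$ containing a plane $\Pi$. Then $\Phi([\Pi]-h^2/d)=[\mathbb P^k]-h^k/d$. The square of this class is an integer minus $1/d$, so it is nonzero.

Now let $\gamma$ be a primitive Hodge class on an arbitrary $M$. The class $\Phi(\gamma)$ is carried by $W\cap X$. The argument for the converse in Theorem 1, which is valid for every $d$, gives
$$c^k(\Phi\gamma)\le h_W(d)=\binom{d+k+3}{k+3}.$$
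By hypothesis $\Phi(\gamma)$ is algebraic. Hence so is ${}^t\Phi\,\Phi(\gamma)$, which is a nonzero rational multiple of $\gamma$. ∎
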